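# Thermodynamic formalism for all hyperbolic transcendental functions, and dimension at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish the thermodynamic formalism for every hyperbolic transcendental meromorphic function, with no assumption on growth, poles or tracts. It holds at every parameter above the finiteness threshold of the pressure and fails at every parameter below it. For entire functions we identify this threshold with the eventual hyperbolic dimension. The hyperbolic dimension varies real-analytically wherever it exceeds the threshold, and Mayer's lower bound for it holds without the Hölder hypothesis. Finally, we answer a question of Rempe and Stallard: within one quasiconformal equivalence class of entire functions of class $\mathcal B$, the dimension of the escaping set can take every value in $(1,2)$.

## 1. Introduction

Let $f$ be transcendental meromorphic on $\mathbb C$. Write $J$ for the finite part of its Julia set, $I(f)$ for its escaping set, and $S(f)$ for the closure of its finite critical and asymptotic values. The function is in class $\mathcal B$ if $S(f)$ is bounded. It is *hyperbolic* if the postsingular set $\overline{\bigcup_{n\ge0}f^n(S(f))}$ is a compact subset of the Fatou set. In that case we conjugate by a translation so that $0$ is postsingular.

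The hyperbolic dimension $\operatorname{HypDim}(f)$ is the supremum of the Hausdorff dimensions of hyperbolic sets, that is, of compact, forward invariant, expanding sets. Restricting to hyperbolic sets in $\{|z|\ge R\}$ and letting $R\to\infty$ gives the *eventual hyperbolic dimension* $\operatorname{eHypDim}(f)$ of [DR].

We write $\|Df\|$ for the spherical derivative and
$$D(z)=D_f(z)=\left|\frac{zf'(z)}{f(z)}\right|,\qquad D_n=D_{f^n},$$
for derivatives in the cylindrical metric $|dz|/|z|$. Put $Z_n(t,w)=\sum_{f^n(z)=w}\|Df^n(z)\|^{-t}$. We use the following result.

**Theorem (Barański–Karpińska–Zdunik [BKZ12]).** *If $f$ is hyperbolic and $t>0$, then $P(t)=\lim\frac1n\log Z_n(t,w)\in(-\infty,\infty]$ exists and is independent of $w\in J$. It is the supremum of the pressures of the conformal repellers in $J$. It is non-increasing, $P(2)\le0$, and $\operatorname{HypDim}(f)=\inf\{t:P(t)\le0\}$.*

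Set
$$t_\infty=t_\infty(f)=\inf\{t>0:P(t)<\infty\}\le\operatorname{HypDim}(f)\le2 .$$

### Previous results

Spectral gaps and equilibrium states have been obtained under additional hypotheses.

- Mayer and Urbański [MU08] treat functions of finite order with balanced growth of the derivative, extending work of Barański, Kotus, Urbański and Zdunik on explicit families.
- In [MU20] they treat entire functions with finitely many tracts, of disjoint type or with finite singular set, under conditions on the tracts that make the cylindrical transfer operator converge. Hölder tracts satisfy these conditions.
- See [DR] for Poincaré functions, and [Na] for a class with poles of bounded multiplicity.

For general hyperbolic $f$, [BKZ18] constructs a conformal measure when $P(t)=0$. Analyticity of the hyperbolic dimension is known for certain families [MU08, MU20], but Mayer and Zdunik [MZ] showed that it can fail. Mayer [Ma] proved $\operatorname{HypDim}(f)\ge\Theta$ when $f$ has a Hölder tract with integral means exponent $\Theta$.

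Entire functions $f,g$ are *quasiconformally equivalent* if $\psi\circ f=g\circ\varphi$ for quasiconformal homeomorphisms $\psi,\varphi$ of $\mathbb C$. Rempe and Stallard asked whether such $f,g\in\mathcal B$ must satisfy $\dim I(f)=\dim I(g)$ [ReS, Question 1.7]. This holds for affine equivalence, and when one of the dimensions is $2$. Aspenberg and Cui [AC] gave counterexamples with poles. DeZotti and Rempe-Gillen [DR] showed that $\operatorname{eHypDim}$ is not invariant, but their examples have finite order and hence escaping sets of dimension $2$. To my knowledge the question has remained open for entire functions.

### New results

A probability $m$ on $J$ is *$(t,c)$-conformal* if it gives no mass to poles and $m(fA)=c\int_A\|Df\|^t\,dm$ whenever $f$ is injective on $A$. An *equilibrium state* maximizes $\operatorname{ent}(\eta)-t\chi(\eta)$ among invariant probabilities $\eta$ on $J$ with $\chi(\eta)=\int\log D\,d\eta<\infty$. Hölder continuity refers to the cylindrical metric.

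**Theorem A.** *Let $f$ be any hyperbolic transcendental meromorphic function. Then $P$ is real analytic on $(t_\infty,\infty)$, with $P'<0$. For each $t>t_\infty$:*

1. *In a suitable continuous conformal metric on $J$, the transfer operator has a spectral gap on bounded Hölder functions, with simple leading eigenvalue $e^{P(t)}$.*
2. *There is a unique $(t,e^{P(t)})$-conformal measure $m_t$.*
3. *There is a unique equilibrium state $\mu_t$, and $\operatorname{ent}(\mu_t)-t\chi(\mu_t)=P(t)$. It is equivalent to $m_t$. Bounded Hölder observables have exponential decay of correlations and satisfy the central limit theorem (possibly with zero variance).*

*For $0<t<t_\infty$ there is no equilibrium state, and no $(t,c)$-conformal measure for any $c$.*

Now let $f$ be any meromorphic function, and let $\Omega\not\ni0$ be a nonempty union of logarithmic tracts of $f$ over $\{|w|>R\}$. Define
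$$\theta(\Omega)=\inf\Big\{t>0:\ \sum_{z\in\Omega,\ f(z)=w}\frac{D(z)^{-t}}{\log^N(2+|z|)}<\infty\ \text{ for some }N\Big\}.$$
By Koebe's theorem this does not depend on the choice of $w$ with $|w|>R$.

**Theorem B.**

1. *If $f$ is hyperbolic and entire, then $t_\infty(f)=\operatorname{eHypDim}(f)$.*
2. *For all $f$ and $\Omega$ as above, $\operatorname{eHypDim}(f)$ and $\dim I(f)$ are at least $\theta(\Omega)$. Moreover $\theta(\Omega)\ge\Theta$ for each tract in $\Omega$, Hölder or not. (The definition of $\Theta$ is recalled in §5.)*

A holomorphic family $(f_\lambda)$ is *natural* if $f_\lambda\circ\varphi_\lambda=\psi_\lambda\circ f_{\lambda_0}$, where $\varphi_\lambda,\psi_\lambda$ are homeomorphisms of $\mathbb C$ that depend continuously on $\lambda$ and equal the identity at $\lambda_0$. Examples are the families $\lambda f$ and, locally, the Eremenko–Lyubich parameter spaces.

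**Theorem C.** *Let $(f_\lambda)$ be a natural family with $f_{\lambda_0}$ hyperbolic. Then $P(f_\lambda,t)$ is real analytic near $(\lambda_0,t_0)$ for every $t_0>t_\infty(f_{\lambda_0})$. If $\operatorname{HypDim}(f_{\lambda_0})>t_\infty(f_{\lambda_0})$, then $\operatorname{HypDim}(f_\lambda)$ is real analytic near $\lambda_0$.*

Thus every hyperbolic entire function falls into one of two cases.

- If $\operatorname{HypDim}>\operatorname{eHypDim}$, there is a unique conformal measure of exponent $\operatorname{HypDim}$, with an equivalent exponentially mixing invariant probability, and the dimension varies analytically.
- Otherwise the whole hyperbolic dimension is carried by every neighbourhood of infinity. The examples of [MZ] show that the preceding conclusions can then fail.

**Theorem D.** *There are pairwise quasiconformally equivalent entire functions $f_c\in\mathcal B$, indexed by the parameters $c\ne0$ in the main cardioid of the Mandelbrot set, such that*
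$$\dim I(f_c)=\dim J(z^2+c).$$
*These dimensions take every value in $(1,2)$.*

We make no claim at the endpoint $t=t_\infty$. The functions $f_c$ have infinitely many singular values, and we do not settle the Rempe–Stallard question within the Speiser class.

**Method.** Earlier work fixes a metric and imposes conditions under which the transfer operator converges. The cylindrical operator can, however, diverge for every $t$ (§8). We instead build the metric from the Poincaré series of $f$ at an exponent $s\in(t_\infty,t)$. The spare exponent $t-s$ then gives compactness at infinity. Weights of this kind go back to Vere-Jones [VJ]; compare Cyr and Sarig [CS]. For the cylindrical operator, decay obtained from a spare exponent appears in [MU20, Theorem 4.1].

## 2. Basic estimates

Let $f$ be hyperbolic. Let $\mathcal K$ be a compact forward invariant subset of the Fatou set containing $S(f)$ and $0$, and choose $R$ with $\mathcal K\subset\{|z|<R\}$. Write $d$ for cylindrical distance, $B(w,r)$ for cylindrical balls, and $\mathbb D(a,r)$ for Euclidean discs. Put $X=J\cup\{|w|\ge2R\}$. Fix $\delta\in(0,\frac12)$ such that $B(w,4\delta)$ misses $\mathcal K$ for all $w\in X$.

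For $w\in X$, every branch $g$ of $f^{-n}$ is univalent on $B(w,4\delta)$ and omits $0$. Apply Koebe's theorems to $u\mapsto\log g(we^u)$, whose image contains no disc of radius greater than $\pi$. For $w'\in B(w,2\delta)$ we get
$$D_n(gw)\ge\frac\delta\pi,\qquad \Big|\log\frac{D_n(gw)}{D_n(gw')}\Big|\le C\,d(w,w'),\qquad d(gw,gw')\le C\,\frac{d(w,w')}{D_n(gw)},\tag{2.1}$$
with $C$ depending only on $\delta$.

By Rippon and Stallard [RiS], there are $c>0$ and $\gamma>1$ such that
$$D_n(z)\ge c\gamma^n\qquad(z\in f^{-n}(J)).\tag{2.2}$$

We also need the Eremenko–Lyubich estimate
$$D(z)\ge\tfrac12\log(|f(z)|/R)\qquad(R<|f(z)|<\infty).\tag{2.3}$$
Indeed, each component of $f^{-1}(\{R<|w|<\infty\})$ covers this punctured disc and lies in a simply connected domain omitting $0$. Its hyperbolic density $|f'|/(|f|\log(|f|/R))$ is therefore at least $1/(2|z|)$.

Finite exceptional values are asymptotic values, so they are not in $J$. The blowing-up property of Julia sets [Be] therefore gives:

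**(2.4)** If $U$ is open and meets $J$, and $w\in J$, then $f^{-n}(w)\cap U\neq\emptyset$ for all large $n$.

Finally, put
$$\mathcal L_tu(w)=\sum_{f(z)=w}D(z)^{-t}u(z),\qquad \sigma(z)=\frac{|z|}{1+|z|^2}.$$
The function $\log\sigma$ is $1$-Lipschitz for $d$. Since $\|Df\|=D\cdot(\sigma\circ f)/\sigma$, we have
$$\mathcal L_t^n(\sigma^t)=\sigma^tZ_n(t,\cdot).\tag{2.5}$$

## 3. The adapted metric and the spectral gap

**Lemma 3.1.** *If $P(s)<\infty$, there are $\Lambda<\infty$ and $h:J\to(0,\infty)$ such that $h\ge\sigma^s$, $\log h$ is Lipschitz, and $\mathcal L_sh\le\Lambda h$.*

*Proof.* Put $u_n=\mathcal L_s^n(\sigma^s)$. By (2.1), uniformly in $n$,
$$u_n(w')\le e^{Cd(w,w')}u_n(w)\qquad(w,w'\in X,\ d(w,w')\le\delta).\tag{3.1}$$
Suppose some $u_n$ were infinite at a point of $J$. It would then be infinite on a relatively open subset of $J$. By (2.4), $u_{n+k}(w)=\infty$ for any $w\in J$ and all large $k$, contradicting $P(s)<\infty$.

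Hence, for $\Lambda>e^{P(s)}$, the series
$$h=\sum_{n\ge0}\Lambda^{-n}u_n$$
converges on $J$. Clearly $h\ge\sigma^s$ and $\mathcal L_sh\le\Lambda h$. The function $h$ also satisfies (3.1), so it is finite on $X$, because $J$ is unbounded. Since $X$ is the union of a compact set and a half-cylinder, the uniform local Lipschitz bound for $\log h$ is a global one. ∎

Fix $s>t_\infty$, this function $h$, and $\alpha\in(0,1]$. Let $\mathcal H$ be the space of bounded $\alpha$-Hölder functions on $(J,d)$, with norm $\|u\|=\|u\|_\infty+[u]_\alpha$. For $t>s$ put
$$M_tu=h^{-1}\mathcal L_t(hu).$$
This is the transfer operator for the metric $h^{1/t}|dz|/|z|$. Lemma 3.1, (2.1) and (2.3) give the key estimate
$$M_t1(w)\le\Lambda\sup_{f(z)=w}D(z)^{-(t-s)}\le\frac{C}{(1+\log^+|w|)^{t-s}}.\tag{3.2}$$

**Proposition 3.2.** *Let $t>s$ and $T=e^{-P(t)}M_t$. There are a strictly positive $\rho\in\mathcal H$, a probability $\nu$ of full support on $J$, and $\kappa<1$, such that $T\rho=\rho$, $T^*\nu=\nu$, $\nu(\rho)=1$, and*
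$$\|T^nu-\nu(u)\rho\|\le C\kappa^n\|u\|\qquad(u\in\mathcal H).\tag{3.3}$$

*Proof.* **Quasi-compactness.** The weight of a branch $g$ in $M_t^n$ is $D_n(gw)^{-t}h(gw)/h(w)$. By (2.1), its logarithm is Lipschitz on $\delta$-balls, uniformly in $n$ and $g$. Comparing branch by branch and using (2.2) gives
$$\|M_t^nu\|\le C\,\|M_t^n1\|_\infty\big(\gamma^{-\alpha n}\|u\|+\|u\|_\infty\big).\tag{3.4}$$
So the spectral radius on $\mathcal H$ is $r=\lim\|M_t^n1\|_\infty^{1/n}$. It is positive because $J$ contains a periodic point.

The image of the unit ball under $M_t$ is equicontinuous, and by (3.2) it vanishes uniformly at infinity. It is therefore totally bounded for $\|\cdot\|_\infty$. Hennion's theorem [He] says that this property, together with inequalities $\|M^nu\|\le r_n\|u\|+R_n\|u\|_\infty$, bounds the essential spectral radius by $\liminf r_n^{1/n}$. Here the bound is $\gamma^{-\alpha}r<r$. Put $T=M_t/r$; we show below that $r=e^{P(t)}$.

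**Eigenfunction and eigenmeasure.** Quasi-compactness gives an eigenfunction $u$ with $\|u\|_\infty=1$ and eigenvalue of modulus $1$. Then $T^n1\ge|u|$ for all $n$, so $(x-T)^{-1}1$ is unbounded as $x\downarrow1$. Thus $1$ is a pole of the resolvent, say of order $k$. The operator
$$\Pi=\lim_{x\downarrow1}(x-1)^k(x-T)^{-1}$$
is nonzero and positive, and $T\Pi=\Pi T=\Pi$. Hence $\rho=\Pi1$ is a nonzero, nonnegative fixed point of $T$. By (2.4), $\rho>0$ everywhere.

Fix $w_0\in J$. The positive functional $\ell(u)=\Pi u(w_0)/\rho(w_0)$ is $T$-invariant, and $\ell(1)=1$. On functions vanishing at infinity it is given by a finite measure $\nu$, and $T^*\nu=\nu$. By (3.2), $T1$ vanishes at infinity, so
$$\nu(J)=\nu(T1)=\ell(T1)=1.$$
By (2.4), $\nu$ has full support. Rescale $\rho$ so that $\nu(\rho)=1$.

**Peripheral spectrum.** Let $Tu=\omega u$ with $|\omega|=1$ and $u\neq0$. Integrating $|u|\le T|u|$ against $\nu$ shows that $T|u|=|u|$. By (2.4), $u$ has no zero. Equality in the triangle inequality gives
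$$\frac{u(z)}{|u(z)|}=\omega^n\frac{u(w)}{|u(w)|}\qquad(z\in f^{-n}(w)).$$
By (2.4) there are $z_n\in f^{-n}(w)$ with $z_n\to w$. Hence $\omega^n\to1$, so $\omega=1$.

A fixed point $u-c\rho$ with a zero must vanish identically, so the eigenspace is $\mathbb C\rho$. There is no Jordan block, because $(T-1)u=\rho$ would give $\nu(\rho)=0$. This proves (3.3).

**The eigenvalue.** The function $u=\sigma^t/h$ is bounded and has a Lipschitz logarithm, so $u\in\mathcal H$. By (2.5), $M_t^nu=u\,Z_n(t,\cdot)$. Now (3.3) gives $r=e^{P(t)}$. ∎

**Lemma 3.3.** *Let $b_\zeta:f^{-1}(J)\to\mathbb C$ depend holomorphically on $\zeta$ in an open subset of $\mathbb C^k$. Suppose that for some $C,\delta'>0$ independent of $\zeta$,*
$$\operatorname{Re}b_\zeta\le C-s\log D,\qquad |b_\zeta(gw)-b_\zeta(gw')|\le C\,d(w,w')^\alpha$$
*for all branches $g$ of $f^{-1}$ and all $w,w'\in J$ with $d(w,w')\le\delta'$. Then*
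$$N_\zeta u(w)=h(w)^{-1}\sum_{f(z)=w}e^{b_\zeta(z)}h(z)u(z)$$
*is a holomorphic family of bounded operators on $\mathcal H$.*

*Proof.* The series is dominated termwise by $e^C\|u\|_\infty\,\mathcal L_sh/h$. The branch comparison used for (3.4) bounds $\|N_\zeta\|$ uniformly. Each function $\zeta\mapsto N_\zeta u(w)$ is holomorphic. Cauchy's formula then gives a power series for $N_\zeta$ that converges in operator norm. ∎

## 4. Proof of Theorem A

Given $t>t_\infty$, choose $s\in(t_\infty,t)$. Proposition 3.2 proves (1). A simple isolated eigenvalue depends holomorphically on the operator, so Lemma 3.3 with $b_\zeta=-\zeta\log D$ shows that $P$ is real analytic.

**Conformal measures.** A probability $m$ is $(t,e^{P(t)})$-conformal exactly when the locally finite measure $\nu'=(h/\sigma^t)m$ satisfies $T^*\nu'=\nu'$. Since $\sigma^t/h$ is bounded, normalizing $(\sigma^t/h)\nu$ gives such a measure $m_t$.

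For uniqueness, take any such $\nu'$ and a nonzero, compactly supported $u\ge0$ in $\mathcal H$. Fatou's lemma and (3.3) give $\nu(u)\nu'(\rho)\le\nu'(u)<\infty$. Since $u\le C\rho$, we have $T^nu\le C\rho$. Dominated convergence then gives $\nu'(u)=\nu(u)\nu'(\rho)$, so $\nu'$ is a multiple of $\nu$.

**Statistical properties.** The probability $\mu_t=\rho\nu$ is invariant and equivalent to $m_t$. For $u\in\mathcal H$ and bounded $v$, (3.3) gives
$$\int u\cdot v\circ f^n\,d\mu_t=\int T^n(u\rho)\,v\,d\nu=\mu_t(u)\mu_t(v)+O(\kappa^n\|u\|\|v\|_\infty).$$

For real $u$, apply Lemma 3.3 to $b_\zeta=-t\log D-P(t)+i\zeta u$. The characteristic function of the $n$-th Birkhoff sum of $u$ is $\nu(N_\zeta^n\rho)$. Expanding the leading eigenvalue to second order at $\zeta=0$ gives the central limit theorem, by Nagaev's standard argument.

**A generator of finite entropy.** Let $\eta$ be invariant with $\chi(\eta)<\infty$. By (2.1) and (2.2), there is $\delta_1\le\delta$ such that all pullbacks of $\delta_1$-balls centred in $J$ have diameter less than $\delta$, and these diameters tend to $0$ with the length of the pullback.

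Partition $f^{-1}(J)$ first by the value $j=\lfloor D\rfloor$. Then cut each part by a cylindrical grid whose cells have diameter less than, but comparable to, $\delta_1/(4(j+1))$. Call the resulting partition $\beta$.

Only $O(N^4)$ atoms meet $\{D\le N,\ |\log|z||\le N\}$. So the atoms can be numbered in such a way that the one containing $z$ has index
$$k(z)\le C(1+D(z)+|\log|z||)^4.$$
By (2.3) and invariance, $\log k$ is $\eta$-integrable. Hence $H_\eta(\beta)\le C+2\int\log k\,d\eta<\infty$.

Suppose $z,z'$ lie in one atom. By Koebe's quarter theorem, $z'\in g(B(fz,\delta_1))$, where $g$ is the branch with $g(fz)=z$. So $f$ is injective on atoms. By induction, if $z$ and $z'$ have the same itinerary, then $z'$ lies in the pullback of $B(f^nz,\delta_1)$ along the orbit of $z$, for every $n$. Thus $z=z'$, and $\beta$ is a one-sided generator. Consequently
$$\operatorname{ent}(\eta)=-\int\log p_\eta\,d\eta<\infty,$$
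where $p_\eta(z)$ is the conditional mass of $z$ in the fibre $f^{-1}(fz)$.

**The variational principle.** Put $V=\log(h\rho)$ and $p=e^{-P(t)}D^{-t}e^{V-V\circ f}$. The weights $p$ sum to $1$ on each fibre. In particular, $V-V\circ f\le P(t)+t\log D$ has integrable positive part. Truncating $V$ at $\pm N$ and using monotone convergence shows that $V-V\circ f$ is integrable with integral $0$. Therefore
$$\operatorname{ent}(\eta)-t\chi(\eta)-P(t)=\int\log(p/p_\eta)\,d\eta\le0,$$
by Jensen's inequality on fibres. Equality holds exactly when $p_\eta=p$ on almost every fibre.

In the case of equality, for $u\in\mathcal H$,
$$\eta(u)=\eta\big(T^n(\rho u)/\rho\big)\longrightarrow\mu_t(u)$$
by bounded convergence, so $\eta=\mu_t$. Conversely, $\mu_t$ has conditional masses $p$. Its exponent is finite, since for $0<\varepsilon<t-s$,
$$\int D^\varepsilon d\mu_t=e^{-P(t)}\nu(M_{t-\varepsilon}\rho)<\infty.$$
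This proves (3). The variational principle and (2.2) also give $P'(t)=-\chi(\mu_t)\le-\log\gamma$.

**The case $t<t_\infty$.** A $(t,c)$-conformal measure satisfies $\int Z_n(t,\cdot)\,dm\le c^n$. By (2.1), the values of $Z_n(t,\cdot)$ on a $\delta$-ball are comparable, uniformly in $n$. This would force $P(t)\le\log c$, which is false.

Repellers have arbitrarily large pressure, so the supremum of $\operatorname{ent}-t\chi$ is infinite. We showed above that each admissible measure has finite entropy. Hence the supremum is not attained. ∎

## 5. Proof of Theorem B

Let $f$ and $\Omega$ be as in Theorem B(2). By a *branch* we now mean a map $\psi$ on $\{\operatorname{Re}\xi>\log R\}$ such that $e^\psi$ is conformal onto a tract in $\Omega$ and $f(e^{\psi(\xi)})=e^\xi$. The proof of (2.3), and Bieberbach's inequality, give
$$|\psi'(\xi)|=\frac1{D(e^{\psi(\xi)})}\le\frac2{\operatorname{Re}\xi-\log R},\qquad\Big|\frac{\psi''(\xi)}{\psi'(\xi)}\Big|\le\frac4{\operatorname{Re}\xi-\log R}.$$
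Choose a positive integer $k_*\ge\log R+210$. On $\operatorname{Re}\xi\ge k_*-10$ the two bounds are at most $1/100$ and $1/50$.

Fix one branch $\psi_0$. The closure of a tract contains no pole. So, as $x\to+\infty$,
$$\operatorname{Re}\psi_0(x)\to\infty,\qquad\operatorname{Re}\psi_0(x)\le2\log x+C,\qquad|\psi_0'(x)|\ge cx^{-4}.\tag{5.1}$$

For integers $k,l\ge k_*$, put
$$\mathcal A(k,l)=\{z\in\Omega:f(z)=e^l,\ |\log|z|-k|\le1\},\qquad A_t(k,l)=\sum_{z\in\mathcal A(k,l)}D(z)^{-t}.$$
For $z\in\mathcal A(k,l)$, let $\psi_z$ be the branch sending $l$ to the principal logarithm of $z$. It maps $\mathbb D(l,10)$ into $\mathbb D(k,4)$, and $|\psi_z'|\ge1/(2D(z))$ on $\mathbb D(l,10)$.

After increasing $k_*$, we have
$$\mathcal A(k,l)\neq\emptyset\qquad(k\ge k_*,\ \ k_*\le l\le k+1).\tag{5.2}$$
Indeed, by (5.1) the circle $|z|=e^k$ meets a tract at a point where $\log|f|\ge k+1$. The circle is not contained in the tract, which is simply connected and omits $0$. So it meets the tract at a point where $|f|=e^l$. Rotating that value to $e^l$ moves $\log z$ by at most $\pi/100$.

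For $K\ge k_*$, restrict the matrix $A_t$ to indices $\ge K$, and set
$$r_K(t)=\limsup_{n\to\infty} A_t^n(K,K)^{1/n}.$$

**Proposition 5.1.** *If $r_K(t)=\infty$ for all $K\ge k_*$, then $\operatorname{eHypDim}(f)\ge t$ and $\dim I(f)\ge t$.*

*Proof.* For $z\in\mathcal A(k,l)$, let $U(z)=\exp\psi_z(\mathbb D(l,10))$. In the conformal coordinate of its tract, this is a disc of radius $10$ centred in $\mathbb Z+2\pi i\mathbb Z$. So it meets at most $N_0$ sets $U(z')$, including itself, where $N_0$ is an absolute constant.

Consider words $(z_1,\dots,z_n)$ with $z_i\in\mathcal A(k_{i-1},k_i)$, all $k_i\ge K$, and $k_0=k_n=K$. Each gives a map
$$\Psi=\psi_{z_1}\circ\dots\circ\psi_{z_n}:\mathbb D(K,10)\to\mathbb D(K,4).$$
If the images of two words meet, then $U(z_i)\cap U(z_i')\ne\emptyset$ for every $i$. Hence any finite set of words splits into at most $N_0^n$ classes, each with pairwise disjoint images.

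Choose $n$ with $A_t^n(K,K)>(2^tN_0)^n$. We obtain a finite family $\Phi_K$ of maps with disjoint images such that
$$\sum_{\Psi\in\Phi_K}\inf|\Psi'|^t>1 .$$
The limit set of $\Phi_K$ has dimension at least $t$. Its exponential is $f^n$-invariant, and together with its forward images forms a hyperbolic set in $\{|z|\ge e^{K-4}\}$. This proves the first claim.

For the second claim, use (5.2) to pick connecting branches $\chi_K:\mathbb D(K+1,10)\to\mathbb D(K,4)$. Form infinite compositions by taking, for $K=k_*,k_*+1,\dots$, first $n_K$ letters from $\Phi_K$ and then $\chi_K$. The exponentials of all the resulting limit points escape.

Choose the letters independently, giving $\Psi$ a probability at most $\inf|\Psi'|^t$. Let $\omega$ be an initial word whose next letter comes from $\Phi_K$, and let $a_\omega$ be the modulus of the derivative of its composition at $K$. Then:

- the mass of $\omega$ is at most $C_Ka_\omega^t$;
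- by Koebe's theorem, limit points in different children of $\omega$ are at least $c_Ka_\omega$ apart;
- $a_\omega\le100^{-n_{K-1}}$ if $K>k_*$.

The constants $C_K,c_K$ do not depend on the numbers $n_j$. Given $t'<t$, we may therefore choose each $n_{K-1}$ so large that $C_Ka_\omega^t\le(c_Ka_\omega)^{t'}$.

For any set of limit points, consider their longest common initial word. The estimates above show that the set has mass at most $C\operatorname{diam}^{t'}$. The mass distribution principle gives $\dim I(f)\ge t'$. ∎

**Proposition 5.2.** *Suppose $r_K(t)<\infty$ for some $K$. Then $\theta(\Omega)\le t$. If moreover $f$ is hyperbolic and entire, and $\Omega=\{|f|>R\}$ with $R$ as in §2, then $P(t)<\infty$.*

*Proof.* Take $\Lambda>r_K(t)$, and put $v_l=\sum_{n\ge0}\Lambda^{-n}A_t^n(K,l)$ for $l\ge K$. By (5.2), $v_l>0$. Every $A_t^n(K,K)$ is finite, because $A_t(K,K)>0$ and $r_K(t)<\infty$. Since $A_t^n(K,l)A_t(l,K)\le A_t^{n+1}(K,K)$ and $A_t(l,K)>0$, each $v_l$ is finite. By construction,
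$$\sum_{k\ge K}v_kA_t(k,l)\le\Lambda v_l.\tag{5.3}$$

For large $l$, (5.1) provides $k\in[K,3\log l]$ with $A_t(k,l)\ge cl^{-4t}$. Hence $v_l\ge c\Lambda^{-1}l^{-4t}v_k$, and induction gives
$$v_l\ge c'l^{-4t-1}.\tag{5.4}$$
Now (5.3) with $l=K$ shows that the series defining $\theta(\Omega)$ converges with $N=4t+1$.

Let $f$ be hyperbolic and entire. Define
$$\tilde h(z)=\inf_{k\ge K}v_k\,e^{t|\log|z|-k|}.$$
By (5.4), $\tilde h>0$. Its logarithm is $t$-Lipschitz, so $\tilde h\ge c\sigma^t$. Put $F=\mathcal L_t\tilde h$.

By (5.3), the preimages with $|z|\ge e^K$ contribute at most $e^t\Lambda v_l$ to $F(e^l)$. The other preimages are finite in number. For large $l$ there are none, because $f$ is entire. So $F(e^l)\le Cv_l$ for all $l\ge K$.

Each term $|\psi'(\xi)|^t\tilde h(e^{\psi(\xi)})$ of $F(e^\xi)$ has a $t$-Lipschitz logarithm on $\operatorname{Re}\xi\ge K$, since $t/50+t/100\le t$. Therefore, for $|w|\ge e^K$,
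$$F(w)\le\inf_{l\ge K}Cv_l\,e^{t(|\log|w|-l|+\pi)}=C'\tilde h(w).$$

By Koebe's theorem, $F$ is then locally bounded throughout the unbounded component of $\mathbb C\setminus\mathcal K$. This component contains $J$, because by the maximum principle the iterates are bounded on every other component. Hence $\mathcal L_t\tilde h\le C''\tilde h$ on $J$. By (2.5), $P(t)\le\log C''$. ∎

**Proof of B(1).** If $t>\operatorname{eHypDim}(f)$, the two propositions give $P(t)<\infty$. So $t_\infty\le\operatorname{eHypDim}(f)$.

Conversely, let $t>t_\infty$. By (3.2), there is $R_1$ such that $M_t1(w)\le\frac12$ for $|w|\ge R_1$. Let $Y$ be a hyperbolic set sufficiently far from the origin, and cover it by finitely many balls $B(w_i,\delta)$ with $w_i\in Y$.

For every $n$, the pullbacks of these balls along orbits in $Y$ cover $Y$. By (2.1), the corresponding points $z\in f^{-n}(w_i)$ lie in a fixed bounded set, and their orbits up to time $n$ stay in $\{|w|\ge R_1\}$. For these points,
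$$\sum_z D_n(z)^{-t}h(z)\le2^{-n}h(w_i).$$
So the sum of the $t$-th powers of the diameters in the cover is $O(2^{-n})$. Hence $\dim Y\le t$. ∎

**Proof of B(2).** If $t<\theta(\Omega)$, then $r_K(t)=\infty$ for all $K$ by Proposition 5.2, and Proposition 5.1 applies.

It remains to compare $\theta$ with $\Theta$. Let $\varphi$ map the right half-plane conformally onto a tract, with $f\circ\varphi=Re^\xi$. Let $\ell_T$ be the diameter of $\varphi(\{0<\operatorname{Re}\xi<2T,\ |\operatorname{Im}\xi|<T\})$. After a change of variable, Mayer's integral means spectrum satisfies
$$\beta_\infty(t)-t+1=\limsup_{T\to\infty}\frac1{\log T}\log\int_{\frac{T}{1+2\pi}\le|y|\le T}\Big(\frac{|\varphi'(1+iy)|}{\ell_T}\Big)^tdy .$$
Let $\Theta$ be the supremum of those $t$ for which this is positive. For a Hölder tract this is the unique zero considered in [Ma].

Suppose the expression is positive at $t$. Fix $x\ge1$, and consider the points $\xi_j=x+2\pi ij$ with $|2\pi j|<T$. We have $|\varphi(\xi_j)|\le C\ell_T$, so
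$$D(\varphi(\xi_j))^{-1}\ge c|\varphi'(\xi_j)|/\ell_T.$$
By Koebe's distortion theorem, $\sum_jD(\varphi(\xi_j))^{-t}\ge T^\varepsilon$ for some $\varepsilon>0$ and arbitrarily large $T$. Koebe's growth theorem gives $\log(2+|\varphi(\xi_j)|)\le C\log T$. So the series defining $\theta$ diverges for every $N$, and $t\le\theta(\Omega)$. ∎

## 6. Proof of Theorem C

Take $\lambda_0=0$ and $f=f_0$. We work on a ball of parameters, which we shrink as needed.

**Stability.** The postsingular set of $f$ is a compact subset of finitely many attracting basins. So it has a bounded open neighbourhood $U$ with $f(\overline U)\subset U$. Since $S(f_\lambda)=\psi_\lambda(S(f))$, a single compact set $\mathcal K\subset U$ contains $0$, $S(f_\lambda)$ and $f_\lambda(\overline U)$ for all small $\lambda$. Thus each $f_\lambda$ is hyperbolic, its Julia set $J_\lambda$ misses $U$, and (2.1) holds uniformly in $\lambda$.

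Continue a repelling cycle holomorphically. If $w(\lambda)\in J_\lambda$ is holomorphic, then $\psi_\lambda^{-1}(w(\lambda))$ avoids $S(f)$ and lifts through $f$. Hence all preimages of $w(\lambda)$ move continuously, and therefore holomorphically, over the whole ball. By uniqueness of lifts, the backward orbit of the cycle moves without collisions. The $\lambda$-lemma [MSS] extends this motion to a holomorphic motion $H_\lambda:J\to J_\lambda$ conjugating $f$ to $f_\lambda$.

For distinct $w,w'\in J$, the function $\lambda\mapsto H_\lambda w/H_\lambda w'$ omits $0,1,\infty$. Given $\varepsilon>0$, the Schwarz–Pick lemma in $\mathbb C\setminus\{0,1\}$ shows that for small $\lambda$,
$$d(H_\lambda w,H_\lambda w')\le C\,d(w,w')^{1/2}\quad\text{if }d(w,w')\le\delta,\qquad |H_\lambda w|\ge c|w|^{1-\varepsilon}.\tag{6.1}$$

**The potential.** We complexify the potential as in [MU08]. The required bounds turn out to hold automatically. Put $\mathcal D_\lambda(z)=zf_\lambda'(z)/f_\lambda(z)$ and
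$$a_\lambda(z)=\log\frac{\mathcal D_\lambda(H_\lambda z)}{\mathcal D_0(z)},\qquad a_0=0.$$
By (2.1), $\operatorname{Re}a_\lambda(z)\ge-\log(\pi D(z)/\delta)$. The Borel–Carathéodory inequality gives, on a smaller ball,
$$|a_\lambda(z)|\le C|\lambda|\log(\pi D(z)/\delta).\tag{6.2}$$

Let $z=gw$ and $z'=gw'$, where $g$ is a branch of $f^{-1}$ and $d(w,w')\le\delta'$ is small. By (6.1) and uniqueness of lifts, $H_\lambda z$ and $H_\lambda z'$ come from one branch of $f_\lambda^{-1}$ on $B(H_\lambda w,\delta)$. By (2.1) and (6.1), the real part of $a_\lambda(z)-a_\lambda(z')$ is $O(d(w,w')^{1/2})$. A second use of Borel–Carathéodory gives
$$|a_\lambda(z)-a_\lambda(z')|\le C\,d(w,w')^{1/2}.\tag{6.3}$$

Choose $s\in(t_\infty(f),t_0)$ and $\alpha=\frac12$. By (6.2) and (6.3), Lemma 3.3 applies near $(t_0,0,0)$ to
$$b_{t,\lambda,\lambda'}=-t\Big(\log D+\tfrac12a_\lambda+\tfrac12\overline{a_{\overline{\lambda'}}}\Big).$$
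So the operators $N_{t,\lambda,\lambda'}$ have a simple dominant eigenvalue $e(t,\lambda,\lambda')$ that depends holomorphically on the parameters.

**Identifying the eigenvalue.** Let $t$ be real, $\lambda'=\bar\lambda$, and $N=N_{t,\lambda,\bar\lambda}$. By (6.1) with $t(1-\varepsilon)>s$, the function $u=(\sigma\circ H_\lambda)^t/h$ lies in $\mathcal H$. Moreover,
$$N^nu(w)=u(w)\,Z_n(f_\lambda;t,H_\lambda w).$$
Hence $P(f_\lambda,t)\le\log|e(t,\lambda,\bar\lambda)|$.

For the reverse inequality, fix $w\in J$ and a nonzero, compactly supported $u_0\ge0$ in $\mathcal H$. The leading spectral projection of $u_0$ is nonzero at $w$ for the base parameter, hence for nearby parameters. Since $u\ge cu_0$ and $N$ is positive, the reverse inequality follows. Thus $P(f_\lambda,t)=\log|e(t,\lambda,\bar\lambda)|$ is real analytic.

Finally, suppose $t_0=\operatorname{HypDim}(f)>t_\infty$. Then $P(t_0)=0$ and $P'(t_0)<0$. Bowen's formula and the implicit function theorem complete the proof. ∎

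## 7. Proof of Theorem D

We compose a Poincaré function, whose tract has a fractal boundary, with a function whose tract is very thin. The first bounds $\dim I$ from below through Theorem B. The second prevents the dimension from being any larger. Write
$$\Sigma_t(F,w)=\sum_{F(z)=w}D_F(z)^{-t}.$$

### The Poincaré function

Let $Q=Q_c=z^2+c$, with $c\ne0$ in the main cardioid, and put $d_c=\dim J(Q)\ge1$. Let $\varrho$ be the multiplier of the repelling fixed point. Let $L=L_c$ be the entire solution of $L(\varrho z)=Q(L(z))$ that sends $0$ to this fixed point, with $L'(0)=1$. Then $S(L)$ is the postcritical set of $Q$ [MP]. In particular it lies in the filled Julia set, and so in $\overline{\mathbb D}(0,2)$.

The next lemma is essentially contained in [DR, MU20].

**Lemma 7.1.** *If $t>d_c$, then $\Sigma_t(L,w)\to0$ as $w\to\infty$. If $t<d_c$ and $|w|>2$, the part of $\Sigma_t(L,w)$ coming from $|z|\le|\varrho|^n$ grows exponentially in $n$.*

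*Proof.* Take a small fundamental annulus $A=\{r\le|\zeta|<|\varrho|r\}$, compactly contained in a disc on which $L$ is univalent. Since $J(Q)$ is connected, it meets the interior of $L(A)$. For $z=\varrho^n\zeta$ with $\zeta\in A$, we have $|zL'(z)|\asymp|(Q^n)'(L\zeta)|$. So the contribution of $\varrho^nA$ to $\Sigma_t(L,w)$ is comparable to
$$G_n(w)=|w|^t\sum_{y\in Q^{-n}(w)\cap L(A)}|(Q^n)'(y)|^{-t}.$$

For $w$ outside the filled Julia set, the sets $Q^{-n}(w)$ approach $J(Q)$. Bounded distortion and the classical theory of mixing repellers [Ru] give $G_n(w)\asymp e^{np(t)}$ for large $n$, locally uniformly in $w$. Here $p(t)$ is the pressure of $Q$, which has the sign of $d_c-t$. This proves the second claim.

For $t>d_c$, the sum $G=\sum_{n\ge0}G_n$ is locally bounded outside the filled Julia set. For large $|w|$, we have $\Sigma_t(L,w)\asymp G(w)$ and
$$G(w)=\sum_{Q(u)=w}\Big(\frac{|w|}{2|u|^2}\Big)^tG(u)\le(2^{1-t}+o(1))\max_{Q(u)=w}G(u).$$
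Since $t>1$, iterating this inequality gives $G(w)\to0$. ∎

### The thin function

There is an entire function $E_0$ that is bounded outside the half-strip $\{\operatorname{Re}z>0,\ |\operatorname{Im}z|<\pi\}$ and equals $\exp(e^z)+O(1)$ inside it [PS, Part III, Problems 158–160].

Where $|E_0(z)|$ is large, $\operatorname{Re}z$ is large and $|\operatorname{Im}z|<\pi/2$. Cauchy's estimate then gives $E_0'(z)=e^z\exp(e^z)+O(1)$. For large $|w|$, Rouché's theorem shows that the solutions of $E_0(z)=w$ are given by $e^z=\log w+2\pi ij+o(1)$, with one solution for each $j\in\mathbb Z$. Hence $E_0\in\mathcal B$, and for $t>1$,
$$\Sigma_t(E_0,w)\le C\sum_j|\log w+2\pi ij|^{-t}\longrightarrow0\qquad(w\to\infty).\tag{7.1}$$

Choose a disc $\Delta$ disjoint from $S(E_0)$. Precompose $E_0$ with an affine map to obtain a function $E$ for which one component $\Delta'$ of $E^{-1}(\Delta)$ contains $\overline{\mathbb D}(0,10)$. Then $E$ still satisfies (7.1) and is bounded outside a half-strip. Define
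$$f_c=E\circ L_c .$$
Since $S(f_c)\subset S(E)\cup E(S(L_c))$, we have $f_c\in\mathcal B$.

### Lower bound

Fix a large $w$ and a point $u\in E^{-1}(w)$. If $L(z)=u$, then $D_{f_c}(z)=D_E(u)D_L(z)$. By Lemma 7.1, $\theta(\Omega)\ge d_c$, where $\Omega$ is the union of all tracts of $f_c$. Theorem B(2) gives $\dim I(f_c)\ge d_c$.

### Upper bound

We use a covering argument of the kind used for thin tracts in [ReS]. Let $g=L\circ E$. If $z\in I(f_c)$, then $E(g^n(Lz))=f_c^{n+1}(z)\to\infty$, so $L(z)\in I(g)$. It therefore suffices to bound $\dim I(g)$.

Fix $t>d_c$. The chain rule, Lemma 7.1 and (7.1) give $\Sigma_t(g,w)\to0$. Choose $R$ so large that $\{|w|\ge R/e\}$ misses $S(g)$ and $\Sigma_t(g,\cdot)\le\frac12$ there. In particular, inverse branches of $g$ contract the cylindrical metric on this set. Let
$$Y=\{y:|g^n(y)|\ge R\text{ for all }n\ge0\}.$$

For large $R$, the set $Y$ lies in the half-strip of $E$. So $Y_j=Y\cap\{j\le|y|<j+1\}$ has cylindrical diameter at most $C/j\le\frac12$. Pick $w_j\in Y_j$ whenever $Y_j$ is nonempty.

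Let $y\in Y$ and $g^n(y)\in Y_j$. Pull $B(g^n(y),1)$ back along the orbit of $y$. By contraction, all the pullbacks stay in $\{|w|\ge R/e\}$. By Koebe's theorem, the resulting preimage $z$ of $w_j$ satisfies
$$d(y,z)\le \frac{C}{j\,D_{g^n}(z)}.$$
For each $j$, the sum of $D_{g^n}(z)^{-t}$ over all such $z$ is at most $2^{-n}$. Thus $Y$ is covered by balls whose radii satisfy
$$\sum(\text{radius})^t\le C\,2^{-n}\sum_jj^{-t}\longrightarrow0 .$$
So $\dim Y\le t$. Since $I(g)\subset\bigcup_ng^{-n}(Y)$, we conclude that $\dim I(f_c)=d_c$.

### Quasiconformal equivalence

For two admissible parameters $c,c'$ there is a quasiconformal map $\psi$ of $\mathbb C$ with $\psi\circ Q_c=Q_{c'}\circ\psi$ [MSS]. The germ $\varphi=L_{c'}^{-1}\circ\psi\circ L_c$ at $0$ satisfies $\varphi(\varrho z)=\varrho'\varphi(z)$. It therefore extends to a quasiconformal map of $\mathbb C$ with $\psi\circ L_c=L_{c'}\circ\varphi$.

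*Making $\psi$ compactly supported.* Choose a smooth Jordan domain $V$ containing the filled Julia set of $Q_c$, such that $\overline V$ and $\psi(\overline V)$ lie in $\mathbb D(0,10)$. Interpolation in an annulus gives a quasiconformal map $\psi_1$ that equals $\psi$ on $\overline V$ and the identity outside $\mathbb D(0,10)$.

The map $\psi_1\circ\psi^{-1}$ is the identity on $\psi(\overline V)$, a neighbourhood of $S(L_{c'})$. Each tract of $L_{c'}$ over the complement is a universal cover with connected boundary. On each tract take the lift that is the identity on the boundary, and extend by the identity off the tracts. This gives a quasiconformal map $\varphi_1$ with
$$\psi_1\circ L_c=L_{c'}\circ\varphi_1.$$

*Passing through $E$.* Let $\eta=E\circ\psi_1\circ(E|_{\Delta'})^{-1}$ on $\Delta$, and let $\eta$ be the identity elsewhere. Lift $\eta$ to each component of $E^{-1}(\Delta)$. This gives
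$$\eta\circ E=E\circ\eta'\circ\psi_1,$$
where $\eta'$ is supported in the components other than $\Delta'$, compactly in each.

Those components are simply connected and miss $S(L_{c'})\subset\Delta'$. Lifting component by component therefore gives $\eta'\circ L_{c'}=L_{c'}\circ\varphi_2$. The supports form locally finite families, and lifting does not change the dilatation. So $\eta'$ and $\varphi_2$ are quasiconformal, and
$$\eta\circ f_c=E\circ\eta'\circ\psi_1\circ L_c=f_{c'}\circ\varphi_2\circ\varphi_1 .$$

### The range of dimensions

By Ruelle [Ru], $d_c$ is real analytic and $d_c=1+|c|^2/(4\log2)+O(|c|^3)$. This already answers the Rempe–Stallard question in the negative.

McMullen [Mc] showed that for each primitive $p$-th root of unity $\lambda$ there are $\lambda_n\to\lambda$ with $|\lambda_n|<1$ and $\liminf\dim J(\lambda_nz+z^2)\ge2p/(p+1)$. Hence $\sup d_c=2$. The punctured cardioid is connected, so $d_c$ takes every value in $(1,2)$. ∎

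## 8. The cylindrical metric does not suffice

**Proposition 8.1.** *There is a hyperbolic entire function with $\mathcal L_t1(w)=\infty$ for every $t>0$ and all large $|w|$.*

*Proof.* Take $a_n=(n+2)!$ for $n\ge1$. From the half-strip $\{x>0,\ |y|<2\}$ remove the slits
$$\{a_n+1\le x\le a_{n+1},\ |y|=1\}\quad\text{and}\quad\{x=a_{n+1},\ 1\le|y|\le2\}.$$
The resulting simply connected domain $\mathcal T$ has long dead-end channels of width $1$. Let $\tau$ map $\mathcal T$ conformally and symmetrically onto the right half-plane, with $\tau(+\infty)=\infty$.

By Harnack's inequality, $\operatorname{Re}\tau(a_n+2+\frac32i)$ tends to infinity and is at most $e^{Ca_n}$. The function $\operatorname{Re}\tau$ is positive and harmonic, and vanishes on the walls and end of each channel. It therefore decays along the channel at a fixed exponential rate. Since $a_{n+1}/a_n\to\infty$, for large $n$ it equals $10$ at a point of the $n$-th channel at distance $\frac12$ from $\partial\mathcal T$. It lies between $5$ and $20$ on a disc of fixed radius around that point.

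Apply Bishop's theorem [Bi, Theorem 1.1] to the tract $\exp\mathcal T$. It gives an entire $f$ with $S(f)\subset\overline{\mathbb D}(0,e)$, and a quasiconformal map $\varphi$ of $\mathbb C$, such that $f(\varphi(e^\zeta))=e^{\tau(\zeta)}$ wherever $\operatorname{Re}\tau>2$.

By quasisymmetry, there are $z_n\to\infty$ and $c>0$ with $e^5\le|f|\le e^{20}$ on $\mathbb D(z_n,c|z_n|)$. Cauchy's estimate gives $D(z_n)\le C$. By Koebe's theorem, each $w$ with $|w|>e$ then has infinitely many preimages on which $D$ is bounded. Finally, $\lambda f$ is hyperbolic for small $\lambda\ne0$, and $D_{\lambda f}=D_f$. ∎

Theorem A applies to this function at every $t>t_\infty$, and $t_\infty\le2$.
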